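\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\renewcommand\theassumption{(A-\arabic{assumption})}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Extended states on arbitrary trees]{Extended states and the Anderson transition on arbitrary trees of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

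\begin{abstract}
Let $T$ be an infinite tree of bounded degree with adjacency operator $A$, and let $V$ be an i.i.d.\ random potential. We study the operator $A+V$ without assuming that $T$ is periodic or stationary. We prove that if all degrees are at least three, then weak uniform, Gaussian or Cauchy disorder produces purely absolutely continuous spectrum on an explicit interval around the origin, even when $A$ has no absolutely continuous spectrum. For disorder with a Cauchy component, we also prove that on every tree of bounded degree a weighted branching number separates the absolutely continuous energies from the singular ones. These results are counterparts, for trees without any symmetry, of the theorems of Klein (Adv.\ Math., 1998) and of Aizenman and Warzel (J.\ Eur.\ Math.\ Soc., 2013).
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Anderson model on a tree}

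Let $T$ be an infinite tree whose degrees are at most $D$, and let $A$ be its adjacency operator on $\ell^2(T)$. The Anderson model on $T$ is the random self-adjoint operator
\begin{equation}
H=A+V,
\end{equation}
where $V$ is multiplication by i.i.d.\ real random variables $(V_x)_{x\in T}$. Denote by $\mu_x$ the spectral measure of $H$ at $\delta_x$. We say that $H$ has \emph{Lebesgue spectrum} on an open set $I\subseteq\R$ if the restriction of every $\mu_x$ to $I$ is equivalent to Lebesgue measure on $I$. In that case the spectrum of $H$ contains $I$ and is purely absolutely continuous there.

The study of this model on regular trees goes back to Abou-Chacra, Anderson and Thouless \cite{AAT}. Klein \cite{Klein} proved that on such trees the absolutely continuous spectrum of $A$ survives weak disorder, and other proofs were given in \cite{ASW,FHS}. Aizenman and Warzel \cite{AW} then found a criterion for absolutely continuous spectrum on regular trees which almost complements the fractional moment criterion for localization \cite{AM}.

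It is natural to ask whether extended states are caused by the branching of the tree alone, or whether they also need its symmetry. A stability theorem cannot answer this question, because a general tree may have no absolutely continuous spectrum to begin with. Indeed, Breuer and Frank \cite{BF} showed that on a spherically symmetric tree of bounded degree, $A$ has purely singular spectrum unless the sequence of degrees is eventually periodic.

In this paper we show that branching is enough. We also locate the transition on an arbitrary tree, in the spirit of the theorems of Lyons \cite{Lyons} on percolation and of Lyons and Pemantle \cite{LP} on random walk in a random environment.

\subsection{Cauchy projections and the weighted branching number}

Fix a root $o$. For $x\in T$ we write $|x|$ for its distance to $o$, $x^-$ for its parent and $\ch(x)$ for the set of its children. The subtree formed by $x$ and its descendants is $T_x$, and $S_n(x)$ is the set of descendants at distance $n$ from $x$. A \emph{cutset} is a finite set $\Pi$ of vertices, none of which descends from another, that meets every infinite simple path starting at $o$.

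For $z=E+i\eta\in\C^+$, let $\Gamma_x=\Gamma_x(z)=\langle\delta_x,(H_{T_x}-z)^{-1}\delta_x\rangle$, where $H_{T_x}$ is the restriction of $H$ to $T_x$. The Schur complement formula gives (see \cite[Proposition 16.1]{AWbook})
\begin{equation}\label{eq:rec}
\Gamma_x=-\Big(z-V_x+\sum_{y\in\ch(x)}\Gamma_y\Big)^{-1}.
\end{equation}
Thus for $y\in\ch(x)$ we have $\Gamma_x=t(\zeta_y)\Gamma_y$, where matrices act by M\"obius transformations and
\begin{equation}\label{eq:zeta}
t(u)=\begin{pmatrix}0&-1\\1&u\end{pmatrix},\qquad
\zeta_y=z-V_x+\sum_{y'\in\ch(x)\setminus\{y\}}\Gamma_{y'} .
\end{equation}

The letters $\chi,\chi_x$ denote independent standard Cauchy variables. For $w\in\C^+\cup\R$, let $P_w$ be the law of $\re w+\chi\im w$. The \emph{Cauchy projection} of a random variable $X$ with values in $\C^+\cup\R$ is the probability measure $\E P_X$ on $\R$. Let $(U_y)_{y\neq o}$ be independent real random variables such that the law of $U_y$ is the Cauchy projection of $\zeta_y$. For a descending path $x=x_0,x_1,\dots,x_n=y$ and $0<s\le1$, we set
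\begin{equation}\label{eq:W}
M(x,y)=t(U_{x_1})\cdots t(U_{x_n})\in \mathrm{SL}_2(\R),\qquad
W_{s,z}(x,y)=\E\|M(x,y)\|^{-s}.
\end{equation}
We abbreviate $W_{s,z}(y)=W_{s,z}(o,y)$. Note that $M(x,y)$ is the transfer matrix of a one-dimensional model with independent real potentials.

When $V_x$ has a density $\rho$, let $J_\rho$ be the open set of points near which $\rho$ is bounded below by a positive constant. We use the following assumptions. The second one concerns a given energy $E$.

\begin{assumption}\label{A1}
$V_x$ has a density $\rho$ such that $\rho(u)\le C_0(1+u^2)^{-1}$ for some $C_0<\infty$.
\end{assumption}

\begin{assumption}\label{A2}
Either $J_\rho=\R$, or else $E\in J_\rho$ and every vertex has at least two children.
\end{assumption}

\begin{assumption}[Cauchy component]\label{A3}
$V_x=V'_x+\gamma\chi_x$ for some $\gamma>0$, where the $V'_x$ are i.i.d.\ and independent of the $\chi_x$.
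\end{assumption}

Under Assumption \ref{A3}, the weights \eqref{eq:W} do not change when the pair $(V,z)$ is replaced by $(V',z+i\gamma)$; see Lemma \ref{lem:component}. We use the latter pair to define them for real $z=E$ as well. The \emph{weighted branching number} is then
\begin{equation}\label{eq:b}
b(E)=\sup\Big\{\theta>0:\ \inf_{\Pi}\sum_{y\in\Pi}\theta^{-|y|}W_{1,E}(y)>0\Big\},
\end{equation}
where $\Pi$ runs over all cutsets. With all weights equal to one, this would be the branching number of \cite{Lyons}.

\subsection{Main results}

Our first result gives extended states on every tree of bounded degree and minimal degree at least three.

\begin{theorem}\label{thm:extended}
Let $T$ be any tree whose degrees lie between $d$ and $D$, where $3\le d\le D<\infty$, and suppose that Assumption \ref{A1} holds. Then almost surely $H$ has Lebesgue spectrum on $I$ in each of the following cases.
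\begin{enumerate}[\rm (a)]
\item $|V_x|\le\lambda$ almost surely, and $I=\{E\in J_\rho:|E|<d-2-\lambda\}$.
\item $V_x=\lambda\omega_x$, where $\omega_x$ has moments of all orders and $0<\lambda<\lambda_0$, and $I=\{E\in J_\rho:|E|<d-2-\varepsilon\}$. Here $\varepsilon>0$ is arbitrary, and $\lambda_0>0$ depends only on $\varepsilon$, $d$, $D$ and the law of $\omega_x$.
\item $V_x=\lambda\chi_x$ with $\lambda>0$, and $I=\{E\in\R:E^2+\lambda^2<(d-2)^2\}$.
\end{enumerate}
\end{theorem}

Our second result locates the transition. It holds at every strength of the disorder, and the tree may have leaves and vertices of degree two.

\begin{theorem}\label{thm:transition}
Let $T$ be any infinite tree of bounded degree, and suppose that Assumptions \ref{A1} and \ref{A3} hold. Then $b$ is continuous. Almost surely, $H$ has Lebesgue spectrum on $\{E:b(E)>1\}$ and has no absolutely continuous spectrum in $\{E:b(E)<1\}$.
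\end{theorem}

\begin{remark}
For pure Cauchy disorder, $U_y$ is a Cauchy variable whose parameter is computed from the adjacency operators of subtrees at the point $E+i\gamma$. So $b(E)$ involves no unknown distribution. We make no claim on the set $\{b=1\}$, and we do not decide whether the spectrum in $\{b<1\}$ is pure point. Assumption \ref{A3} is used to control the dependence of the weights on $z$ uniformly over the tree. The delocalization criterion itself, Theorem \ref{thm:criterion} below, does not need it.
\end{remark}

\begin{example}
Let $V_x$ be uniform on $[-\lambda,\lambda]$ with $0<\lambda\le1/2$. By Theorem \ref{thm:extended}(a), $H$ has Lebesgue spectrum on $(-\lambda,\lambda)$ for every tree of bounded degree and minimal degree at least three. This includes the aperiodic trees of \cite{BF} with such degrees, where the absolutely continuous spectrum is therefore created by the disorder.

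The interval cannot be enlarged for this class of trees. On the biregular tree with degrees $3$ and $D>3$, the spectrum of $A$ is contained in $\{0\}\cup\{|E|\ge\sqrt{D-1}-\sqrt2\}$; see \cite{MW}. Hence any given energy with $|E|>\lambda$ lies outside the spectrum of $H$ once $D$ is large.

For weak Gaussian disorder, Theorem \ref{thm:extended}(b) gives the interval $(-1+\varepsilon,1-\varepsilon)$ on all trees with degrees between $3$ and $D$.
\end{example}

The closest earlier results beyond regular trees are the stability theorem of Keller, Lenz and Warzel \cite{KLW} for trees of finite cone type, and the theorems of Keller \cite{Keller} and of Arras and Bordenave \cite{AB} for Galton--Watson trees with a concentrated offspring distribution. The averaged spectral measure of the adjacency operator of supercritical Galton--Watson trees is studied in \cite{BCS}. On regular trees, recent work includes mobility edges for large degree \cite{AL}, the phase diagram at low disorder \cite{DS}, and new proofs of extended states \cite{JLW,JL}. Absolutely continuous spectrum has also been obtained on the hyperbolic square lattice \cite{BO} and, in the preprint \cite{OAI}, on Euclidean lattices of dimension at least three. In all these works the graph is homogeneous, either exactly, up to finitely many types, or in distribution. To our knowledge, Theorems \ref{thm:extended} and \ref{thm:transition} are the first delocalization results for i.i.d.\ disorder on trees that require nothing of this kind.

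We rely on several known ideas. The mechanism of delocalization through rare resonances, and the role of the exponent $s=1$, are due to Aizenman and Warzel \cite{AW}, whose proof uses that the $\Gamma_x$ have a common law. The passage from \eqref{eq:rec} to a real recursion by Cauchy projection goes back, as far as we know, to Miller and Derrida \cite{MD}. It is used by Drogin and Smart \cite{DS}, from whom we take the name, and who also describe the projection as the exit law of a Brownian motion. Scalar recursions on general trees are a standard tool for classical models; see \cite{PP}. The new step here is to stop the Brownian motion on a compact set before it exits. This gives a monotone comparison between subtrees whose Green functions have unrelated laws.

\subsection{Outline of the proofs}

Both delocalization statements are deduced from the following criterion.

\begin{theorem}\label{thm:criterion}
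Suppose that Assumption \ref{A1} holds, and that Assumption \ref{A2} holds for all $E$ in an open set $I$. Suppose that for each $E\in I$ there exists $\theta_0>1$ such that, for every $s\in[1/2,1)$,
\begin{equation}\label{eq:criterion}
\limsup_{\eta\downarrow0}\ \inf_\Pi\sum_{y\in\Pi}\theta_0^{-|y|}W_{s,E+i\eta}(y)>0 .
\end{equation}
Then almost surely $H$ has Lebesgue spectrum on $I$.
\end{theorem}

We measure the distance of $\Gamma_x$ from the real line by a single number $\kappa_x=\E\phi(\Gamma_x)$. The function $\phi$ is superharmonic on $\C^+$, vanishes on $\R$, and is harmonic outside a compact set $K$. Since \eqref{eq:rec} is holomorphic, $\kappa_x$ can only decrease when we move each $\Gamma_y$, $y\in S_n(x)$, by a Brownian motion until it hits $K\cup\R$. This operation preserves $\kappa_y$. If the $\kappa_y$ are small, then most of the stopped points are real, and a single non-real point is carried from $y$ to $x$ by the real matrix $M(x,y)$. A resonance estimate shows that this step costs only a factor of order $\|M(x,y)\|^{-1}$. We obtain an inequality of the form
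\[
\kappa_x\ge\sum_{y}(\text{weight of }y)\,\min\{\kappa_y,\delta\},
\]
uniformly in $\eta$ (see Proposition \ref{prop:block}), and this can be iterated on any tree.

For Theorem \ref{thm:extended}, we show that near the origin the $\ell^1$ norm of a solution of the eigenvalue equation grows exponentially along cutsets. Jensen's inequality transfers this growth to the weights (see Lemma \ref{lem:jensen}). The same lemma, together with conservation of the current, gives the singular part of Theorem \ref{thm:transition}.

Section \ref{sec:aux} contains the preliminary estimates. Theorem \ref{thm:criterion} is proved in Section \ref{sec:criterion}, Theorem \ref{thm:extended} in Section \ref{sec:extended}, and Theorem \ref{thm:transition} in Section \ref{sec:transition}.

\section{Auxiliary results on the tree recursion}\label{sec:aux}

Assumption \ref{A1} is in force from now on.

\subsection{Boundary values and spectral type}

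Call $E\in\R$ \emph{regular} if almost surely, for every choice of the root and every $x$, the limit $\Gamma_x(E+i0)$ exists, is finite and is nonzero. Since the $\Gamma_x$ are Herglotz functions, Fubini's theorem shows that almost every $E$ is regular. At $z=E+i0$ with $E$ regular, \eqref{eq:rec} gives
\begin{equation}\label{eq:current}
\im\Gamma_x=|\Gamma_x|^2\sum_{y\in\ch(x)}\im\Gamma_y .
\end{equation}

\begin{lemma}\label{lem:type}
Let $I$ be open and let $p(E)=\Prob(\im\Gamma_o(E+i0)>0)$. If $p>0$ almost everywhere on $I$, then almost surely $H$ has Lebesgue spectrum on $I$. If $p=0$ almost everywhere on $I$, then almost surely $H$ has no absolutely continuous spectrum in $I$.
\end{lemma}

\begin{proof}
The argument is standard; compare \cite{AW}. Put $G_x(z)=\langle\delta_x,(H-z)^{-1}\delta_x\rangle$. Let $E$ be regular and $n>|x|$. The trees $T_y$ with $|y|=n$ remain subtrees of descendants when the root is moved to $x$, and they cover all but finitely many vertices. By \eqref{eq:current} for the root $x$, we have $\im G_x(E+i0)>0$ if and only if $\im\Gamma_y(E+i0)>0$ for some $y$ with $|y|=n$. Up to null sets, this event is therefore the same for all $x$ and is a tail event. Hence $p(E)\in\{0,1\}$. The density of the absolutely continuous part of $\mu_x$ is $\pi^{-1}\im G_x(E+i0)$. By Fubini's theorem, it only remains to exclude a singular part in the first case.

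Write $G_x(z)=-(z-V_x+\Sigma_x(z))^{-1}$, where $\Sigma_x$ does not depend on $V_x$. Let $\mathcal N$ be the set of $E\in I$ at which $\Sigma_x(E+i0)$ does not exist as a point of $\C^+$. This set does not depend on $V_x$, and it is almost surely Lebesgue null. It carries the singular part of $\mu_x|_I$, because $G_x(E+i0)$ is finite on $I\setminus\mathcal N$. The spectral averaging identity $\int\mu_x(\mathcal N)\,\mathrm{d}V_x=\mathrm{Leb}(\mathcal N)$ of \cite{SW} now gives $\mu_x(\mathcal N)=0$ almost surely.
\end{proof}

\subsection{The balayage order}

Let $\mathcal S$ be the set of real functions that are continuous on the compact set $\C^+\cup\R\cup\{\infty\}$ and superharmonic on $\C^+$. For random variables with values in $\C^+\cup\R$, we write $X\succeq X'$ if $\E f(X)\ge\E f(X')$ for all $f\in\mathcal S$.

Since $P_w$ is harmonic measure, $X\succeq X'$ holds when the law of $X'$ is the Cauchy projection of $X$. Moreover, $X\succeq X'$ implies that $X$ and $X'$ have the same Cauchy projection. To see this, test with $f$ and $-f$, where $f$ is the harmonic extension of a continuous function on $\R\cup\{\infty\}$.

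Let $\nu_x$ be the Cauchy projection of $\Gamma_x(z)$, and let $\xi_x$ have law $\nu_x$. Let $v_x$ have the law of $E-V_x+\eta\chi$, with $\chi$ independent of $V_x$; this is the Cauchy projection of $z-V_x$. We take all the variables $\xi_x$ and $v_x$ to be independent. For $B\subseteq\ch(x)$, set
\[
Z_{x,B}=v_x+\sum_{y\in B}\xi_y .
\]

\begin{lemma}\label{lem:monotone}
Let $X_y$, $y\in\ch(x)$, be independent of each other and of $v_x$, and suppose that $\Gamma_y\succeq X_y$. Then
\[
\Gamma_x\succeq-\Big(v_x+\sum_{y\in\ch(x)}X_y\Big)^{-1}.
\]
Moreover, for every $x$ and every $y\in\ch(x)$,
\begin{equation}\label{eq:realrec}
\xi_x\overset{d}{=}-1/Z_{x,\ch(x)},\qquad U_y\overset{d}{=}Z_{x,\ch(x)\setminus\{y\}} .
\end{equation}
\end{lemma}

\begin{proof}
If $f\in\mathcal S$ and $w_0\in\C^+\cup\R$, then $w\mapsto f(w+w_0)$ and $w\mapsto f(-1/w)$ belong to $\mathcal S$. Hence the order is preserved by sums of independent variables, as one sees by replacing the summands one at a time. It is also preserved by $w\mapsto-1/w$. The denominator above is almost surely nonzero, since $\eta>0$ and so $v_x$ has a density. This proves the first claim.

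Now take $X_y=\xi_y$. We get $\Gamma_x\succeq-1/Z_{x,\ch(x)}$, and in the same way $\zeta_y\succeq Z_{x,\ch(x)\setminus\{y\}}$. The right-hand sides are real, so their laws are the Cauchy projections of the left-hand sides.
\end{proof}

The proof did not use Assumption \ref{A1}, so Lemma \ref{lem:monotone} holds for any i.i.d.\ potential.

\begin{lemma}\label{lem:component}
Under Assumption \ref{A3}, the pairs $(V,z)$ and $(V',z+i\gamma)$ give the same laws for $\xi_y$ and $U_y$, for every $z\in\C^+$.
\end{lemma}

\begin{proof}
The two pairs give the same law for $v_x$. On a finite tree this law determines all the $\nu_x$ through \eqref{eq:realrec}. If we truncate $T$ at depth $n$ and let $n\to\infty$, then the functions $\Gamma_x$ converge by strong resolvent convergence, and so their Cauchy projections converge weakly. Hence the $\nu_x$ agree on $T$, and by \eqref{eq:realrec} so do the laws of the $U_y$.
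\end{proof}

\subsection{Bounds on the densities}

From now on we fix an energy $E$ satisfying Assumption \ref{A2} and let $0<\eta\le1$. The letters $c,C$ denote positive constants that may depend on $E$, $\rho$ and $D$, but not on $\eta$ or on the vertices. A further dependence on $s$ is shown by a subscript. We often drop the index $z$.

\begin{lemma}\label{lem:upper}
The densities of $Z_{x,B}$, $U_y$ and $\xi_x$ are at most $C(1+u^2)^{-1}$.
\end{lemma}

\begin{proof}
Each $Z_{x,B}$ has density at most $C_0$. By \eqref{eq:realrec}, each $\xi_y$ then has density at most $C_0u^{-2}$. The density of $\eta\chi$ is at most $u^{-2}$.

If $p_1\le C(1+u^2)^{-1}$ and $p_2\le Cu^{-2}$ are probability densities, then $p_1*p_2\le C'(1+u^2)^{-1}$. Indeed, the convolution is at most $\sup p_1$, and in the integral defining $p_1*p_2(u)$ one of the two arguments has modulus at least $|u|/2$. Starting from $\rho$ and using this at most $D+1$ times, we get the bound for $Z_{x,B}$, and hence for $U_y$. The bound for $\xi_x$ follows because $P_i$ is invariant under $u\mapsto-1/u$.
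\end{proof}

The next two lemmas are needed only when $J_\rho\neq\R$.

\begin{lemma}\label{lem:zero}
Let $T$ be a rooted tree of bounded degree in which every vertex has at least two children. Then $0$ belongs to the essential spectrum of $A$.
\end{lemma}

\begin{proof}
Write $A_x$ for the adjacency operator of $T_x$. We use the following observation twice. Suppose that $y,y'$ are distinct siblings and that $A_y$ and $A_{y'}$ both have nonzero kernel vectors. A nontrivial linear combination $f$ of these vectors satisfies $f(y)+f(y')=0$. Then $f$ is a nonzero kernel vector of $A_x$ for every proper ancestor $x$ of $y$.

We first show that no $A_x$ is invertible. Otherwise let $f=A_x^{-1}\delta_x$. Since $A_x$ exchanges the even and odd generations of $T_x$, the function $f$ vanishes on the even ones. So for every $y$ in an odd generation, $f|_{T_y}\in\ker A_y$. By the observation, each vertex of an even generation has at most one child at which $f\neq0$. The equation at $x$ then gives a child $y$ with $f(y)=1$. The equation at a child of $y$ gives a grandchild of $y$ at which $f=-1$, and so on. This contradicts $f\in\ell^2$.

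Now suppose that $A$ is Fredholm. Each $A_x$ is a direct summand of a finite rank perturbation of $A$, so it is Fredholm. Being self-adjoint and not invertible, it has a nonzero kernel. By the observation, every $T_x$ supports a nonzero kernel vector of $A$. There are infinitely many disjoint subtrees $T_x$, which is a contradiction.
\end{proof}

Since $E\in J_\rho$, we can fix $r>0$ such that $\rho\ge c$ on $[E-2r,E+2r]$. As $\Prob(|\eta\chi|\le r)\ge c$, the density of $v_x$ is then at least $c$ on $[-r,r]$.

\begin{lemma}\label{lem:support}
Suppose that every vertex has at least two children. For every $L_0<\infty$ there exists $c(L_0)>0$, independent of $x$ and $\eta$, such that $\Prob(|\xi_x-u|<r)\ge c(L_0)$ for all $|u|\le L_0$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:zero}, every rooted tree in which each vertex has between $2$ and $D$ children carries a two-dimensional space of finitely supported functions on which $\|Af\|\le\frac r4\|f\|$. These trees form a compact set in the local topology. Hence there is $L=L(r,D)$ such that the space can always be chosen with supports within distance $L-2$ of the root.

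Let $\mathcal B$ be the set of vertices of $T_x$ at distance less than $L$ from $x$. By iterating \eqref{eq:realrec}, we represent $\xi_x$ in law as a continued fraction $\Phi(\mathbf v,\boldsymbol\xi)$ in the independent variables $\mathbf v=(v_{x'})_{x'\in\mathcal B}$ and $\boldsymbol\xi=(\xi_y)_{y\in S_L(x)}$. Where no denominator vanishes, $\Phi$ is continuous and equals $\langle\delta_x,h^{-1}\delta_x\rangle$. Here $A_{\mathcal B}$ is the adjacency matrix of $\mathcal B$ and
\[
h=h(\mathbf v,\boldsymbol\xi)=A_{\mathcal B}-\mathrm{diag}\Big(v_{x'}+\sum_{y\in\ch(x')\cap S_L(x)}\xi_y\Big)_{x'\in\mathcal B}.
\]

The vector $\delta_x$ is cyclic for $A_{\mathcal B}+\mathrm{diag}(\mathbf a)$ for almost every $\mathbf a\in\R^{\mathcal B}$. Indeed, cyclicity means that a certain polynomial in $\mathbf a$ does not vanish, so one example suffices. Take $\mathbf a$ with distinct entries and $\varepsilon$ small. The eigenvector of $\varepsilon A_{\mathcal B}+\mathrm{diag}(\mathbf a)$ close to $\delta_{x'}$ has the entry
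\[
(1+O(\varepsilon))\prod_{x''}\frac{\varepsilon}{a_{x'}-a_{x''}}\neq0
\]
at $x$, where $x''\neq x'$ runs over the path from $x'$ to $x$. The eigenvalues are simple, so $\mathbf a/\varepsilon$ is such an example.

Fix $\boldsymbol\xi$ and $u$. Choose $\mathbf v^0\in(-r/4,r/4)^{\mathcal B}$ such that $\delta_x$ is cyclic for $h^0=h(\mathbf v^0,\boldsymbol\xi)$. For $f\neq0$ in the two-dimensional space above, $\|h^0f\|<\frac r2\|f\|$. So $h^0$ has at least two eigenvalues in $(-r/2,r/2)$. By cyclicity they are distinct poles of
\[
\tau\mapsto\langle\delta_x,(h^0-\tau)^{-1}\delta_x\rangle,
\]
and between consecutive poles this function takes every real value. For all but finitely many $\tau$, no denominator vanishes at $\mathbf v^0+\tau\mathbf 1$, and the function equals $\Phi(\mathbf v^0+\tau\mathbf 1,\boldsymbol\xi)$. Therefore $|\Phi(\mathbf v,\boldsymbol\xi')-u'|<r$ for all $\mathbf v$ in a nonempty open subset of $(-r,r)^{\mathcal B}$ and all $(\boldsymbol\xi',u')$ in a neighborhood of $(\boldsymbol\xi,u)$.

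By Lemma \ref{lem:upper}, $\boldsymbol\xi$ lies in a fixed compact cube with probability at least $1/2$. We cover the product of this cube and $[-L_0,L_0]$ by finitely many of the above neighborhoods. The claim follows, because the density of $\mathbf v$ is bounded below on $(-r,r)^{\mathcal B}$ and the ball of radius $L$ in $T_x$ has only finitely many possible shapes.
\end{proof}

\begin{proposition}\label{prop:lower}
The density of $U_y$ is at least $c$ on $[-3,3]$. If $x$ has at least one child, then $\nu_x\ge cP_i$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:upper}, there is $L_1$ such that $|\eta\chi|+\sum_{y\in\ch(x)}|\xi_y|\le L_1$ with probability at least $1/2$. If $J_\rho=\R$, then $\rho$ is bounded below on compact sets, and it follows that every $Z_{x,B}$ has density at least $c$ on $[-3,3]$.

In the other case of Assumption \ref{A2}, the sets $B$ appearing in \eqref{eq:realrec} are nonempty. We condition on all but one of the $\xi_y$, $y\in B$, and apply Lemma \ref{lem:support} to the remaining one with $L_0=L_1+3$. This gives $\Prob(|u-\sum_{y\in B}\xi_y|<r)\ge c$ for $|u|\le3$. Since the density of $v_x$ is at least $c$ on $[-r,r]$, we again find that $Z_{x,B}$ has density at least $c$ on $[-3,3]$. In both cases, the variables $U_y$ and $-1/\xi_x$ thus have densities at least $c$ on $[-3,3]$.

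Now let $y\in\ch(x)$. By the above, the density of $\xi_y$ is at least $cu^{-2}$ for $|u|\ge1$, and $\Prob(|U_y|\le1)\ge c$. Hence the density of $-1/\xi_x\overset{d}{=}U_y+\xi_y$ is at least $cu^{-2}$ for $|u|\ge2$. It is therefore at least $c(1+u^2)^{-1}$ on $\R$, and we conclude by the invariance of $P_i$ under $u\mapsto-1/u$.
\end{proof}

\subsection{Estimates for transfer matrices}

Let $M_1,M_2\in\mathrm{SL}_2(\R)$ have norms $a_1,a_2\ge1$. By the singular value decomposition, there are unit vectors $e,f\in\R^2$ such that, for every real $2\times2$ matrix $N$,
\begin{equation}\label{eq:svd}
0\le\|M_1NM_2\|-a_1a_2|\langle e,Nf\rangle|\le3\|N\|\max\{a_1/a_2,\,a_2/a_1\}.
\end{equation}
If $X$ has density at most $C(1+u^2)^{-1}$, then $\arctan X$ has a bounded density. So for $0<s<1$ and every unit vector $f$,
\begin{equation}\label{eq:angle}
\E|f_1+Xf_2|^{-s}\le\E\left|\frac{f_1+Xf_2}{\sqrt{1+X^2}}\right|^{-s}\le C_s .
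\end{equation}

\begin{lemma}\label{lem:three}
Let $N=M(x,y)$ with $y\in S_3(x)$. For unit vectors $e,f\in\R^2$, $0<s<1$ and $0<\varepsilon\le1$,
\[
\E|\langle e,Nf\rangle|^{-s}\le C_s
\qquad\text{and}\qquad
\Prob\big(|\langle e,Nf\rangle|\le9\varepsilon,\ \|N\|\le36\big)\ge c\varepsilon .
\]
\end{lemma}

\begin{proof}
Write $N=t(U_1)t(U_2)t(U_3)$, $\alpha=U_1e_2-e_1$ and $\beta=f_1+U_3f_2$. Then
\[
\langle e,Nf\rangle=\alpha\beta\,(U_2-u_*),\qquad u_*=e_2/\alpha+f_2/\beta .
\]
The first bound follows by integrating over $U_2$, whose density is bounded, and then applying \eqref{eq:angle} twice.

For the second bound, require $1\le|U_1|,|U_3|\le2$, with the signs chosen so that there is no cancellation in $\alpha$ or in $\beta$. Then $1\le|\alpha|,|\beta|\le3$ and $|u_*|\le2$. Require also $|U_2-u_*|\le\varepsilon$. By Proposition \ref{prop:lower}, this event has probability at least $c\varepsilon$. On it, $|\langle e,Nf\rangle|\le9\varepsilon$, and $\|N\|\le3\cdot4\cdot3$ because $\|t(u)\|\le1+|u|$.
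\end{proof}

For $y\in S_n(x)$ with $n\ge3$, let $M'(x,y)$ be the product of the first $n-3$ factors of $M(x,y)$.

\begin{lemma}\label{lem:weights}
There exists a constant $a\in(0,1)$ such that, for $0<s<1$ and $y\in S_n(x)$,
\begin{equation}\label{eq:compare}
a^n\le W_1(x,y)\le W_s(x,y)\le a^{-(1-s)n}W_1(x,y).
\end{equation}
If $n\ge3$, then moreover
\begin{equation}\label{eq:submult}
\E\|M'(x,y)\|^{-s}\ge c_sW_s(x,y),\qquad W_s(y)\le C_sW_s(x)W_s(x,y).
\end{equation}
\end{lemma}

\begin{proof}
With probability at least $c^n$, all the variables $U$ along the path lie in $[-1,1]$, and then $\|M(x,y)\|\le2^n$. This gives the first inequality in \eqref{eq:compare}. The other two follow from $\|M(x,y)\|\ge1$ and from Jensen's inequality $W_s\le W_1^s$.

By \eqref{eq:svd} and Lemma \ref{lem:three}, a product $N$ of three consecutive factors satisfies
\[
\E\|M_1NM_2\|^{-s}\le C_s\|M_1\|^{-s}\|M_2\|^{-s}
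\]
for fixed $M_1,M_2\in\mathrm{SL}_2(\R)$. The first part of \eqref{eq:submult} follows by taking $M_1=M'(x,y)$ and $M_2=1$. For the second part, write $M(x,y)=NM_2$ and take $M_1=M(o,x)$. We get $W_s(y)\le C_sW_s(x)\,\E\|M_2\|^{-s}$. Finally, $\|NM_2\|\le\|N\|\|M_2\|$ and independence give $W_s(x,y)\ge a^3\,\E\|M_2\|^{-s}$.
\end{proof}

We next compare the weights with the Green function. Put $\psi_{o^-}=1$, $\psi_y=\psi_{y^-}\Gamma_y$, and
\begin{equation}\label{eq:F}
F_y=\psi_{y^-}\,\frac{\Gamma_y+i}{\Gamma_o+i}.
\end{equation}

\begin{lemma}\label{lem:jensen}
For $0<s<1$ we have $\E|F_y|^s\le C_sW_{s,z}(y)$. Under Assumption \ref{A3}, the same bound holds when $F_y$ is computed from the pair $(V',z+i\gamma)$.
\end{lemma}

\begin{proof}
Let $o=x_0,\dots,x_n=y$ be the path to $y$, and define
\[
\ell(u_1,\dots,u_n,w)=\begin{pmatrix}1&i\end{pmatrix}t(u_1)\cdots t(u_n)\begin{pmatrix}w\\1\end{pmatrix}.
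\]
This polynomial is affine in each variable. It has no zero with all variables in $\C^+\cup\R$, since the point $t(u_1)\cdots t(u_n)w$ then lies in $\C^+\cup\R\cup\{\infty\}$ and differs from $-i$. By \eqref{eq:rec}, the matrix $t(\zeta_{x_j})$ maps the vector $(\Gamma_{x_j},1)$ to $-\Gamma_{x_{j-1}}^{-1}(\Gamma_{x_{j-1}},1)$. Hence
\[
|F_y|=\frac{|\Gamma_y+i|}{|\ell(\zeta_{x_1},\dots,\zeta_{x_n},\Gamma_y)|}.
\]

The variables $\zeta_{x_1},\dots,\zeta_{x_n},\Gamma_y$ depend on disjoint sets of potentials, so they are independent. Conditionally on them, we draw independent real variables with laws $P_{\zeta_{x_1}},\dots,P_{\zeta_{x_n}},P_{\Gamma_y}$. The resulting vector has independent coordinates with the laws of $U_{x_1},\dots,U_{x_n},\xi_y$, and we denote it by these letters.

An affine function $l$ without zeros in $\C^+\cup\R$ satisfies $\int\log|l|\,\mathrm{d}P_w=\log|l(w)|$. We apply this to one variable at a time. Fubini's theorem applies because, for real arguments, $\big|\log|\ell|\big|\le\log|w+i|+\sum_j\log(1+|u_j|)$. For real arguments we also have $|\ell|=\|t(u_1)\cdots t(u_n)(w,1)\|$. Therefore
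\[
\log|F_y|=\E\big[-\log\|M(o,y)\hat\xi\|\ \big|\ \zeta_{x_1},\dots,\zeta_{x_n},\Gamma_y\big],
\qquad \hat\xi=\frac{(\xi_y,1)}{\sqrt{1+\xi_y^2}} .
\]
Jensen's inequality gives $\E|F_y|^s\le\E\|M(o,y)\hat\xi\|^{-s}$. We have $\|M(o,y)\hat\xi\|\ge\|M(o,y)\|\,|\langle f,\hat\xi\rangle|$ for a unit vector $f$ that depends only on $M(o,y)$. So the claim follows from Lemma \ref{lem:upper} and \eqref{eq:angle}. By Lemma \ref{lem:component}, the same proof applies to the pair $(V',z+i\gamma)$.
\end{proof}

\section{A criterion for delocalization; proof of Theorem \ref{thm:criterion}}\label{sec:criterion}

\subsection{The resonance estimate}

Let $g(w)=\log\left|\frac{w+i}{w-i}\right|$ be the Green function of $\C^+$ with pole at $i$. For $R\ge1$, define
\begin{equation}
\phi=\min\{1,\sqrt g,Rg\},\qquad K=\{g\ge R^{-2}\},\qquad \kappa_x=\E\phi(\Gamma_x).
\end{equation}
Since $\phi$ is a bounded, concave and nondecreasing function of $g$, it belongs to $\mathcal S$. It is positive on $\C^+$ and vanishes on $\R\cup\{\infty\}$. The set $K$ is a compact subset of $\C^+$. We have $\phi\ge1/R$ on $K$, and $\phi=Rg$ is harmonic on $\C^+\setminus K$.

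For $h\in\mathrm{SL}_2(\R)$, the singular value decomposition gives $g(hi)=2\operatorname{artanh}(\|h\|^{-2})$. Hence $\|h\|^{-2}\le\min\{1,g(hi)\}\le3\|h\|^{-2}$. It follows that $\|h\|\le2R$ whenever $hi\in K$, and that
\begin{equation}\label{eq:phinorm}
\min\{\|h\|^{-1},R\|h\|^{-2}\}\le\phi(hi)\le3\|h\|^{-1}.
\end{equation}

\begin{lemma}\label{lem:resonance}
Let $N$ be as in Lemma \ref{lem:three}. For every $w\in K$ and every $M_1\in\mathrm{SL}_2(\R)$ with $\|M_1\|\le R$,
\[
\E\phi(M_1Nw)\ge c\,\|M_1\|^{-1}\phi(w),
\]
where $c$ does not depend on $R$.
\end{lemma}

\begin{proof}
Write $w=M_2i$ with $M_2\in\mathrm{SL}_2(\R)$, and put $a_j=\|M_j\|$. Thus $a_1\le R$ and $a_2\le2R$. Let $\varrho=\min\{a_1a_2,R\}$ and $\varepsilon=\varrho/(a_1a_2)\le1$. Note that $\max\{a_1/a_2,a_2/a_1\}\le2\varrho$. By \eqref{eq:svd} and Lemma \ref{lem:three}, with probability at least $c\varepsilon$ we have
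\[
\|M_1NM_2\|\le9\varrho+3\cdot36\cdot2\varrho=225\varrho .
\]
Since $\varrho\le R$, the lower bound in \eqref{eq:phinorm} then gives $\phi(M_1Nw)\ge225^{-2}/\varrho$. So $\E\phi(M_1Nw)\ge c/(a_1a_2)$. Finally, $\phi(w)\le3/a_2$ by \eqref{eq:phinorm}.
\end{proof}

\subsection{The block inequality}

Let $S_n^*(x)$ be the set of vertices of $S_n(x)$ that have at least one child.

\begin{proposition}\label{prop:block}
For every $n\ge3$ and $R\ge1$ there exists $\delta>0$ such that, for all $x\in T$ and $0<\eta\le1$,
\[
\kappa_x\ge c\sum_{y\in S_n^*(x)}\E\big[\|M'(x,y)\|^{-1};\ \|M'(x,y)\|\le R\big]\min\{\kappa_y,\delta\}.
\]
The constant $c$ does not depend on $n$ or $R$.
\end{proposition}

\begin{proof}
\emph{Step 1.} Let $y\in S_n^*(x)$. Run a planar Brownian motion from $\Gamma_y$ until it first belongs to $K\cup\R$, and let $Y$ be its final position. By optional stopping, $\Gamma_y\succeq Y$. Since $\phi$ is bounded, continuous and harmonic off $K$, we also have $\E\phi(Y)=\kappa_y$. Write the law of $Y$ as $\sigma_y+\beta_y$, with $\sigma_y$ carried by $K$ and $\beta_y$ by $\R$. Then
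\begin{equation}\label{eq:sigma}
\int\phi\,\mathrm{d}\sigma_y=\kappa_y,\qquad \sigma_y(K)\le R\kappa_y,\qquad
\nu_y=\beta_y+\int P_w\,\sigma_y(\mathrm{d}w).
\end{equation}
The last identity holds because $Y$ and $\Gamma_y$ have the same Cauchy projection.

Put $\varepsilon_y=\min\{1,\delta/\kappa_y\}$, and let $X_y$ have the law
\[
\varepsilon_y(\sigma_y+\beta_y)+(1-\varepsilon_y)\nu_y
=\varepsilon_y\sigma_y+\nu_y-\varepsilon_y\int P_w\,\sigma_y(\mathrm{d}w).
\]
This is a mixture of the laws of $Y$ and $\xi_y$, so $\Gamma_y\succeq X_y$. By compactness of $K$ and Proposition \ref{prop:lower}, there is a constant $C(R)$ such that $P_w\le C(R)\nu_y$ for all $w\in K$. By \eqref{eq:sigma}, the subtracted measure is therefore at most $C(R)R\delta\,\nu_y$. We choose $\delta=(2D^nC(R)R)^{-1}$ and obtain
\begin{equation}\label{eq:minor}
\mathrm{law}(X_y)\ge\varepsilon_y\sigma_y+\Big(1-\frac1{2D^n}\Big)\nu_y .
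\end{equation}
For $y\in S_n(x)\setminus S_n^*(x)$, let $X_y$ have law $\nu_y$.

\emph{Step 2.} Take the $X_y$, $y\in S_n(x)$, independent of each other and of the variables $v$. For the vertices $x'$ of $T_x$ at distance less than $n$ from $x$, define recursively
\[
X_{x'}=-\Big(v_{x'}+\sum_{y\in\ch(x')}X_y\Big)^{-1}.
\]
Repeated use of Lemma \ref{lem:monotone} gives $\kappa_x\ge\E\phi(X_x)$.

Since $|S_n(x)|\le D^n$, expanding the product of the measures in \eqref{eq:minor} shows that the joint law of $(X_y)_{y\in S_n(x)}$ is at least
\[
\frac12\sum_{y\in S_n^*(x)}\varepsilon_y\sigma_y\otimes\bigotimes_{y'\in S_n(x)\setminus\{y\}}\nu_{y'} .
\]
Consider the term indexed by $y$, and fix the value $w\in K$ at $y$. By \eqref{eq:realrec}, the subtrees that branch off the path from $x$ to $y$ produce independent real values with the laws $\nu$. So, again by \eqref{eq:realrec}, the value at $x$ has the law of $M(x,y)w$. As $\phi\ge0$, we get
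\[
\kappa_x\ge\frac12\sum_{y\in S_n^*(x)}\varepsilon_y\int_K\E\phi\big(M(x,y)w\big)\,\sigma_y(\mathrm{d}w).
\]
We now apply Lemma \ref{lem:resonance} conditionally on $M_1=M'(x,y)$, on the event $\|M_1\|\le R$. The claim follows because $\varepsilon_y\int\phi\,\mathrm{d}\sigma_y=\min\{\kappa_y,\delta\}$.
\end{proof}

\begin{corollary}\label{cor:block}
For every $\theta>1$ there exist $s\in[1/2,1)$, $n\ge3$, $R\ge1$ and $\delta>0$ such that the numbers $m_x=\theta^{-|x|}W_s(x)$ satisfy
\begin{equation}\label{eq:flow}
m_x\kappa_x\ge\sum_{y\in S_n^*(x)}m_y\min\{\kappa_y,\delta\}
\end{equation}
for all $x\in T$ and $0<\eta\le1$.
\end{corollary}

\begin{proof}
Let $a$ be as in Lemma \ref{lem:weights}. Choose $s\in[1/2,1)$ such that $(2/a)^{2(1-s)}<\theta$, and put $R=(2/a)^{2n}$. For $y\in S_n(x)$, \eqref{eq:compare} gives $R^{-s}\le(a/2)^n\le2^{-n}W_s(x,y)$. Let $n$ be so large that $2^{-n}\le c_s/2$, with $c_s$ as in \eqref{eq:submult}. Writing $M'=M'(x,y)$, we get from \eqref{eq:submult} that
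\begin{align*}
\E\big[\|M'\|^{-1};\ \|M'\|\le R\big]
&\ge R^{s-1}\big(\E\|M'\|^{-s}-R^{-s}\big)\\
&\ge\frac{c_s}{2}R^{s-1}W_s(x,y)
\ge\frac{c_s}{2C_s}\,(2/a)^{-2(1-s)n}\,\frac{W_s(y)}{W_s(x)} .
\end{align*}
For $n$ large, the coefficient of $W_s(y)/W_s(x)$, multiplied by the constant $c$ of Proposition \ref{prop:block}, is at least $\theta^{-n}$. This proves \eqref{eq:flow}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Fix a regular $E\in I$, and apply Corollary \ref{cor:block} with $\theta=\sqrt{\theta_0}$. The resulting $s,n,R,\delta$ do not depend on $\eta$.

Fix $\eta\in(0,1]$. Since $|\Gamma_y|\le1/\eta$, \eqref{eq:rec} shows that when $V_x$ lies in a given bounded set, $\Gamma_x$ lies in a compact subset of $\C^+$ that does not depend on $x$. Hence $\inf_x\kappa_x>0$. Choose $k$ such that $\delta\theta^{-kn}\le\inf_x\kappa_x$.

Start from the cutset $\{o\}$. As long as the current set contains a vertex $x$ with $\kappa_x<\delta$ and $|x|<kn$, replace $x$ by $S_n^*(x)$. The set remains a cutset, since a vertex without children lies on no infinite path from $o$. By \eqref{eq:flow}, the sum of $m_x\min\{\kappa_x,\delta\}$ over the set never increases. After finitely many steps we reach a cutset $\Pi$ in which every $y$ has $\kappa_y\ge\delta$ or $|y|=kn$. In both cases $\min\{\kappa_y,\delta\}\ge\delta\theta^{-|y|}$. Since $m_o=1$, we conclude that
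\[
\E\phi(\Gamma_o(E+i\eta))\ge\delta\sum_{y\in\Pi}\theta_0^{-|y|}W_{s,E+i\eta}(y).
\]
By \eqref{eq:criterion} and bounded convergence, $\E\phi(\Gamma_o(E+i0))>0$. As $\phi$ vanishes on $\R$, this means that $p(E)>0$, and Lemma \ref{lem:type} applies.
\end{proof}

\section{Extended states near the origin; proof of Theorem \ref{thm:extended}}\label{sec:extended}

In this section every vertex has at least $d-1\ge2$ children. Since $I\subseteq J_\rho$, Assumption \ref{A2} holds on $I$. In cases (a) and (b) we put $V'=V$ and $\gamma=0$. In case (c) we put $V'=0$ and $\gamma=\lambda$. The quantities $\Gamma_x$, $\psi_x$ and $F_x$ are now computed from the pair $(V',\hat z)$, where $\hat z=z+i\gamma$. For $0<\alpha<1$, define the i.i.d.\ variables
\[
q_x=\max\Big\{\alpha,\ \frac{|V'_x-\hat z|+1/\alpha}{d-1}\Big\}.
\]
We write $x<y$ if $x$ is a proper ancestor of $y$.

\begin{lemma}\label{lem:growth}
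For every cutset $\Pi$,
\[
\sum_{y\in\Pi}|F_y|\prod_{x<y}q_x\ge\frac{\alpha}{\sqrt2}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:rec}, we have $\psi_{x^-}=(V'_x-\hat z)\psi_x-\sum_{y\in\ch(x)}\psi_y$. Put $Q_x=\alpha|\psi_{x^-}|+|\psi_x|$. Then
\begin{align*}
Q_x&\le\alpha\sum_{y\in\ch(x)}|\psi_y|+\big(\alpha|V'_x-\hat z|+1\big)|\psi_x|\\
&\le q_x\Big(\sum_{y\in\ch(x)}|\psi_y|+(d-1)\alpha|\psi_x|\Big)\le q_x\sum_{y\in\ch(x)}Q_y .
\end{align*}
By K\H{o}nig's lemma, only finitely many vertices lie outside $\bigcup_{y\in\Pi}T_y$. So we can iterate and get $Q_o\le\sum_{y\in\Pi}Q_y\prod_{x<y}q_x$. It remains to note that $Q_o\ge\alpha|\Gamma_o+i|$, and that $\Gamma_y\in\C^+$ implies
\[
Q_y\le|\psi_{y^-}|(1+|\Gamma_y|)\le\sqrt2\,|\psi_{y^-}|\,|\Gamma_y+i| .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:extended}]
Fix $E\in I$. We first find $\alpha\in(0,1)$, $\theta>1$ and an integer $k$ such that
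\begin{equation}\label{eq:moment}
\E q_x^k\le(4D\theta^k)^{-1}\qquad\text{for all small }\eta .
\end{equation}
In cases (a) and (c), choose $\varepsilon>0$ such that $|V'_x-\hat z|\le d-2-\varepsilon$ for all small $\eta$. In case (b), $\varepsilon$ is given. Put
\[
\alpha=\frac1{1+\varepsilon/2},\qquad
\beta=\max\Big\{\alpha,\ 1-\frac{\varepsilon}{2(d-1)}\Big\}<1,\qquad\theta=\beta^{-1/2},
\]
and choose $k$ with $\beta^{k/2}\le1/(8D)$. Then \eqref{eq:moment} follows from $\E q_x^k\le2\beta^k$. In cases (a) and (c) this holds because $q_x\le\beta$. In case (b) we have $q_x\le\beta+\eta+\lambda|\omega_x|$. So it holds for $\lambda,\eta<\lambda_0$, where $\lambda_0$ depends only on $\varepsilon$, $d$, $D$ and the law of $\omega_x$.

There are at most $D^n$ vertices at depth $n$. By \eqref{eq:moment} and Markov's inequality,
\[
\Prob\Big(\prod_{x<y}q_x>\theta^{-|y|}\text{ for some }y\Big)\le\sum_{n\ge1}4^{-n}=\frac13 .
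\]
On the complementary event, Lemma \ref{lem:growth} gives $\sum_{y\in\Pi}\theta^{-|y|}|F_y|\ge\alpha/2$ for every cutset $\Pi$. Let $s\in[1/2,1)$. Using Lemma \ref{lem:jensen} and the subadditivity of $u\mapsto u^s$, we obtain
\[
C_s\sum_{y\in\Pi}\theta^{-|y|/2}W_{s,z}(y)
\ge\E\Big(\sum_{y\in\Pi}\theta^{-|y|}|F_y|\Big)^s\ge\frac{\alpha}{3}
\]
for every cutset $\Pi$ and all small $\eta$. Thus \eqref{eq:criterion} holds with $\theta_0=\sqrt\theta$, and the result follows from Theorem \ref{thm:criterion}.
\end{proof}

\section{Location of the transition; proof of Theorem \ref{thm:transition}}\label{sec:transition}

Under Assumption \ref{A3} the density $\rho$ is continuous and positive. Hence $J_\rho=\R$, and Assumption \ref{A2} holds for every $E$.

\begin{lemma}\label{lem:lipschitz}
Let $\Lambda=\gamma^{-1}(1+D\gamma^{-2})$. For $z,z'\in\C^+\cup\R$, $0<s\le1$ and $y\in T$,
\[
W_{s,z}(y)\le e^{\Lambda|z-z'||y|}\,W_{s,z'}(y).
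\]
\end{lemma}

\begin{proof}
Let $\zeta$ and $\zeta'$ be the variables \eqref{eq:zeta} at a given vertex for the pairs $(V',z+i\gamma)$ and $(V',z'+i\gamma)$. Both have imaginary part at least $\gamma$, and the resolvent identity gives $|\zeta-\zeta'|\le(1+D\gamma^{-2})|z-z'|$. The gradient in $w$ of the logarithm of the density of $P_w$ has length $1/\im w$. So $P_\zeta\le e^{\Lambda|z-z'|}P_{\zeta'}$. After taking expectations, the same inequality holds between the two laws of each of the $|y|$ independent variables that enter $M(o,y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transition}]
Since $W_{1,E}\le1$, we have $b\le D$. Lemma \ref{lem:lipschitz} gives $b(E)\le e^{\Lambda|E-E'|}b(E')$, so $b$ is continuous.

Suppose that $b(E)>1$, and choose $\theta_0>1$ with $\theta_0^2<b(E)$. If $e^{\Lambda\eta}\le\theta_0$, then for every $s<1$,
\[
\theta_0^{-|y|}W_{s,E+i\eta}(y)\ge\theta_0^{-|y|}W_{1,E+i\eta}(y)\ge\theta_0^{-2|y|}W_{1,E}(y).
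\]
By \eqref{eq:b}, condition \eqref{eq:criterion} holds. Theorem \ref{thm:criterion} then gives Lebesgue spectrum on $\{b>1\}$.

Suppose now that $E$ is regular and that $b(E)<\theta<1$. Let $\Pi$ be a cutset. Iterating \eqref{eq:current} at $z=E+i0$ gives $\im\Gamma_o=\sum_{y\in\Pi}|\psi_{y^-}|^2\im\Gamma_y$. Since $\im\Gamma_y\le|\Gamma_y+i|^2$, it follows that
\[
\frac{\im\Gamma_o}{|\Gamma_o+i|^2}\le\sum_{y\in\Pi}|F_y|^2 .
\]
Choose $s\in(0,1)$ such that $a^{1-s}\ge\theta$, where $a$ is as in Lemma \ref{lem:weights}. By Fatou's lemma, Lemma \ref{lem:jensen}, \eqref{eq:compare} and Lemma \ref{lem:lipschitz},
\begin{align*}
\E\Big(\frac{\im\Gamma_o(E+i0)}{|\Gamma_o(E+i0)+i|^2}\Big)^{s/2}
&\le\sum_{y\in\Pi}\liminf_{\eta\downarrow0}\E|F_y(E+i\eta)|^s\\
&\le C_s\sum_{y\in\Pi}\theta^{-|y|}W_{1,E}(y).
\end{align*}
Since $\theta>b(E)$, the infimum of the last sum over all cutsets is zero. Hence $p(E)=0$ for almost every $E$ in $\{b<1\}$, and Lemma \ref{lem:type} completes the proof.
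\end{proof}

\end{document}
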